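# The gap set problem for cubic graphs is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kollár and Sarnak asked which subsets of $[-3,3]$ can be avoided by the spectra of infinitely many cubic graphs, or of infinitely many planar ones. We prove that both questions are undecidable, already for finite unions of intervals with rational endpoints. More generally, every local rule on labelled cubic graphs can be enforced, up to a local encoding, by restricting where the eigenvalues of an unlabelled cubic graph may lie. The key step is a rigidity theorem for the gap $(-1,1)$ with one narrow window opened in it.

## 1. Introduction

A *cubic graph* is a finite, connected, simple, 3-regular graph, and $\sigma(Y)$ is the adjacency spectrum of $Y$. Following Kollár and Sarnak [10], a closed set $K\subseteq[-3,3]$ is *spectral* if $\sigma(Y)\subseteq K$ for infinitely many cubic graphs $Y$. It is *planar spectral* if this holds for infinitely many planar ones. The complement of a spectral set is a *gap set*. The stated goal of [10] is to determine the gap sets of these two classes.

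**Previous results.** Kollár and Sarnak proved that spectral sets have capacity at least 1 and that every point of $[-3,3)$ lies in a planar gap set. They also showed that $(-2,0)$ and $(-1,1)$ are maximal gap intervals; the gap $(-1,1)$ was found by Guo and Mohar [5]. Guo and Royle [6, 7] classified the cubic graphs avoiding each of these intervals. Huang and Jiang [8] extended the classification for $(-1,1)$ to subcubic graphs. Each classification finds forbidden principal minors and ends with a few infinite families and finitely many sporadic graphs. Most recently, Mim [12] showed that every point of $[-d,d)$ is gapped by $d$-regular expanders.

**New results.** We show that the general problem has no such solution. Call $K$ *rational* if it is a finite union of closed intervals with rational endpoints.

**Theorem A.** *No algorithm decides whether a rational set is spectral, and none decides whether it is planar spectral. Both problems are $\Pi^0_2$-complete.*

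**Corollary.**

1. *No computable function of a rational non-spectral set $K$ bounds the order of the finitely many cubic graphs with spectrum in $K$.*
2. *Some rational set contains the spectrum of an infinite connected 3-regular graph but is not spectral.*
3. *If ZFC is arithmetically sound, then for some rational $K$ it neither proves nor refutes that $K$ is spectral.*

These follow from a universality theorem. A *local rule* consists of a finite set of symbols, a radius $r\ge1$, and a finite list of rooted graphs with symbols on their vertices. A *model* is a triangle-free cubic graph $G$ with symbols on its edges such that every $r$-ball of its line graph is in the list.

**Theorem B.** *From a local rule one can compute a rational set $K$ with the following properties. Every model has an encoding with spectrum in $K$, and all but finitely many cubic graphs with spectrum in $K$ are encodings of models.*

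An *encoding* of $G$, defined in Section 7, is a cubic graph obtained by replacing the vertices and edges of $G$ by pieces of bounded size. Each model has finitely many encodings, and they are planar exactly when the model is.

Undecidability for local rules goes back to Berger [1]; see also [3]. Cubitt, Pérez-García and Wolf [4] proved a different spectral gap problem undecidable, in which the input is a quantum Hamiltonian. Here the input is only a subset of the real line, and we must control all cubic graphs with spectrum in it.

That control comes from the next theorem. A *digon* is a double edge, and a vertex is *plain* if it lies on no digon. A *chain of length $\ell$* between plain vertices $p,p^*$, possibly equal, has the form
$$p - y_1 = x_1 - y_2 = x_2-\cdots-y_\ell=x_\ell-p^*,$$
where $=$ denotes a digon. For a cubic multigraph $H$, with loops allowed, the *truncation* $T(H)$ replaces each vertex by a triangle. Let $Z(H,\ell)$ be obtained from $T(H)$ by replacing each edge $e$ of $H$ by a chain of length $\ell(e)\geq 1$. Put
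$$\alpha=\tfrac{5-\sqrt{13}}2\approx0.697,\qquad \beta=1-\alpha,\qquad z=-2\beta=3-\sqrt{13}\approx-0.606 .$$

**Theorem C.** *There are absolute constants $\varepsilon_0,N_0,C_0>0$ with the following property. Let $Z$ be a finite connected loopless cubic multigraph with more than $N_0$ vertices, at least one of them plain. If $0<\varepsilon\le\varepsilon_0$ and*
$$\sigma(Z)\cap[-1,1]\subseteq[-\alpha-\varepsilon,-\alpha+\varepsilon],$$
*then $Z=Z(H,\ell)$ for some $H$ and $\ell$, and $|z|^{\ell(e)}\le C_0\varepsilon$ for every $e$.*

Sections 2 and 3 prove Theorem C. Section 4 describes the spectrum inside the window by a weighted operator on $H$. Sections 5 and 6 encode local rules in the spectrum of that operator. Sections 7 and 8 prove Theorems B and A. No computer calculation is used.

A bar denotes conjugation in $\mathbb Q(\sqrt{13})$, so $\bar\alpha\approx4.303$ and $\bar z\approx6.606$.

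## 2. Eliminating chains

In Sections 2 and 3, $c$ and $C$ denote positive absolute constants whose values may change.

For $\lambda\in[-1,1]$ define $\zeta\in[-1,-\frac12]$ by $\lambda^2=5+2(\zeta+\zeta^{-1})$. Put $U_k=(\zeta^k-\zeta^{-k})/(\zeta-\zeta^{-1})$, extended continuously to $\zeta=-1$. Let $A_\ell$ be the adjacency matrix of the $2\ell$ inner vertices of a chain. The three-term recurrence gives
$$\det(\lambda-A_\ell)=2^{\ell-1}(2U_{\ell+1}+U_\ell)\ne0 .$$
The diagonal and off-diagonal corner entries of $(\lambda-A_\ell)^{-1}$ are
$$s_\ell=\frac{\lambda U_\ell}{2U_{\ell+1}+U_\ell},\qquad t_\ell=\frac2{2U_{\ell+1}+U_\ell}.$$
In particular,
$$s_\ell(\pm1)=\mp\frac{\ell}{\ell+2},\qquad |t_\ell(\pm1)|=\frac2{\ell+2}.\tag{1}$$
On $[-\frac34,0]$ we have $|\zeta|<0.7$ and, uniformly,
$$s_\ell=g(\lambda)+O(|\zeta|^{2\ell}),\qquad t_\ell=\frac{2(1-\zeta^2)}{2+\zeta}\zeta^\ell+O(|\zeta|^{3\ell}),\qquad g(\lambda)=\frac{\lambda\zeta}{2+\zeta}.\tag{2}$$
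At $\lambda=-\alpha$ we have $\zeta=z$ and $g=\beta$.

Let $Z$ be a connected loopless cubic multigraph with a plain vertex, so that every digon lies in a chain. Given a threshold $L$, call a chain *long* if its length is at least $L$. Let $R$ be what remains after deleting the inner vertices of the long chains. Let $d_v$ count the ends of long chains at $v$, and put $D=\operatorname{diag}(d_v)$. The Schur complement of $A_Z-\lambda$ on $R$ is
$$F(\lambda)=A_R-\lambda+\sum_{\text{long chains}}\bigl(s_\ell(E_{pp}+E_{p^*p^*})+t_\ell(E_{pp^*}+E_{p^*p})\bigr),$$
where $E_{uv}$ are matrix units.

We have $F'\preceq-I$ on $[-1,1]$, and $\|F'\|\le C$ on $[-\frac34,0]$. So the ordered eigenvalues of $F$ are strictly decreasing. Their zeros are exactly the eigenvalues of $Z$ in $[-1,1]$, with multiplicity. By (2),
$$\|F(-\alpha)-M\|\le C|z|^L,\qquad\text{where } M=A_R+\alpha+\beta D.\tag{3}$$

## 3. Proof of Theorem C

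Write $A=A_Z$ and $q(\psi)=\|A\psi\|^2-\|\psi\|^2$. We also write $q$ for the associated bilinear form.

Suppose a chain of length greater than $k$ starts at $p=x_0$, and let $u,u'$ be the other two neighbours of $p$. Put
$$e_p^k=\sum_{j=0}^{k-1}(-1)^j(1-j/k)\,\delta_{x_j}.$$
The identity $(a+2b)^2-b^2=2(a+b)^2+b^2-a^2$ gives
$$Ae_p^k=\delta_u+\delta_{u'}+\xi,\qquad \operatorname{supp}\xi\subseteq\{y_1,\dots,y_k\},\qquad\|\xi\|^2-\|e_p^k\|^2=\tfrac2k-2.\tag{4}$$

The first lemma combines the geodesic test vectors of [10] with the use of root lattices underlying [2, 6, 8].

**Lemma 1.** *There are absolute constants $\rho,N_0$ such that, if $Z$ has more than $N_0$ vertices, then the $\rho$-ball about any plain vertex $o$ supports a vector $\psi\ne0$ with $q(\psi)\le0$.*

*Proof.* Suppose $q$ is positive definite on this ball. Passing to the bipartite double, we may assume that $Z$ is bipartite. A plain vertex has $q(\delta_v)=2$, so two plain vertices in the ball have at most one common neighbour.

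Take a geodesic $o=v_0,u_0,v_1,u_1,\dots$ of length about $\rho-10$, and put $\psi=\sum(-1)^k\delta_{v_k}$. Away from the ends of the geodesic the following hold.

- A digon meeting the geodesic lies on it.
- $A\psi(u_k)$ is $0$ if $u_k$ is plain, and $\pm1$ otherwise.
- Each plain $v_k$ has a third neighbour $w_k$. These are distinct, and $A\psi(w_k)=(-1)^k$.

Digons pair the non-plain $u_k$ with the non-plain $v_k$, so $q(\psi)\le C$. Positivity gives $\|(A^2-1)\psi\|^2\le8q(\psi)\le C$. The vector $(A^2-1)\psi$ is integral. It therefore vanishes within distance 2 of some segment of the geodesic, which is as long as we wish if $\rho$ is large.

The equation $(A^2-1)\psi(v_k)=0$ holds only if $u_{k-1},v_k,u_k$ are all plain or all non-plain. This leaves two cases.

*The segment lies in a chain of length at least 10.* The geodesic enters this chain from a plain vertex $p$. Let $u$ be another neighbour of $p$, and let $v\neq p$ be a neighbour of $u$. By (4), $q(e_p^8)=\frac14$ and $q(e_p^8,\delta_v)\ge1$. Since $q(\delta_v)\le4$, this contradicts positive definiteness.

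*The segment is plain.* Let $v'\ne v_k$ be a neighbour of $w_k$. It is off the geodesic, so $A^2\psi(v')=0$. Thus $v'$ is joined by single edges to $w_k$ and to exactly one other $w_j$, with $j-k$ odd. In particular $v'$ and $w_k$ are plain. The geodesic property gives $j=k\pm1$. The two choices of $v'$ cannot give the same $j$, so there is a plain vertex $v'_k$ adjacent to $w_k$ and $w_{k+1}$.

In the sequence $\dots,v_k,v'_k,v_{k+1},v'_{k+1},\dots$, terms one or two places apart have $q$-inner product 1. These independent vectors of squared norm 2 generate an irreducible root lattice of rank greater than 8, which has type $A$ or $D$. So they have the form $\pm\mathbf e_a\pm\mathbf e_b$.

View them as edges $ab$. By independence they form a connected multigraph with at most one cycle, so a long run of the sequence forms a forest. Three pairwise intersecting edges of a forest share a vertex. Hence the whole run shares one vertex. This contradicts $q(\delta_{v_k},\delta_{v_{k+2}})=0$. ∎

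Now assume the hypotheses of Theorem C. Let $L\ge L_0$, where $L_0$ is a large absolute constant, and let $\varepsilon_0$ be small.

Call $v$ a *port* if $d_v\ge1$. A triangle in $R$ is *full* if it has three ports. It is a *fork* if it has exactly two, and then its third vertex is the *apex*.

**Lemma 2.** *Every $d_v$ is at most 1. Adjacent ports lie in a full triangle or a fork. A non-port has at most one port neighbour, unless it is an apex, in which case it has exactly two. If there are $\tau$ full triangles and $\nu$ forks, then $\dim\ker M=2\tau+\nu$.*

*Proof.* Put $\lambda_0=-\alpha+2\varepsilon$ and $\Delta=F(\lambda_0)-F(1)\succ0$. There is no eigenvalue of $Z$ in $[\lambda_0,1]$, so $F(\lambda_0)$ and $F(1)$ are nonsingular with the same inertia. Hence $\Delta^{-1/2}F(1)\Delta^{-1/2}$ has no eigenvalue in $[-1,0]$, which gives $F(1)\Delta^{-1}F(\lambda_0)\succeq0$. By (1) and (3), the symmetric matrix
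$$Q=(A_R-1-D)\,\bigl(1+\alpha+(2-\alpha)D\bigr)^{-1}(A_R+\alpha+\beta D)$$
satisfies $Q\succeq-0.01\,I$.

Put $\kappa_0=1/(1+\alpha)\approx0.589$. If $d_v=3$ then $Q_{vv}<-1$. If $d_v=2$ then $Q_{vv}\le\kappa_0-3(2-\alpha)/(5-\alpha)<-0.3$. So $d_v\le1$.

A port with $0$, $1$ or $2$ port neighbours has
$$Q_{pp}=2\kappa_0-\tfrac23<0.52,\qquad Q_{pp}=\kappa_0-\tfrac13<0.26,\qquad\text{or}\qquad Q_{pp}=0,$$
respectively. Adjacent ports with no common neighbour would have $Q_{pp'}=-\frac13$. Non-adjacent ports with a common non-port neighbour would have $Q_{pp'}\ge\kappa_0$. Both contradict $Q\succeq-0.01\,I$, and the structural assertions follow.

The conjugate matrix $\bar M$ has the same nullity as $M$. Its diagonal entries are $1$ at ports and $\bar\alpha>4$ elsewhere. Subtract the following squares from its quadratic form:

- $(\psi_u+\psi_v)^2$ for each edge between non-ports, counted with multiplicity;
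- $\frac12(\psi_p+2\psi_u)^2$ for each edge $pu$ at a port $p$ with no port neighbour;
- the square of the sum of $\psi$ over each fork and each full triangle.

What remains is a diagonal form on the non-ports with coefficients at least $\bar\alpha-4>0$. So the kernel consists of the vectors supported on the ports of forks and full triangles that sum to zero on each such triangle. ∎

Let $s(L)$ be the number of plain vertices outside full triangles at threshold $L$. It is nondecreasing in $L$.

**Lemma 3.** *If $\varepsilon\le|z|^L$, then $s(L)\le\frac CL\sum\ell$, where the sum is over all chains of length $\ell<L$.*

*Proof.* We first show that $Z$ has at least $2\tau+\nu+c\,s(L)$ eigenvalues in $[-1,1]$.

For ports $p,p'$ in a common triangle, put $\chi=e_p^2-e_{p'}^2$. By (4), $q(\chi)=0$. These vectors span a space of dimension $2\tau+\nu$ on which $q$ vanishes. A vector is both orthogonal and $q$-orthogonal to $\chi$ if it takes equal values at $p,p'$ and at corresponding vertices of the first two digons of their chains.

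For a fork $\{p,p',u\}$ whose apex $u$ has third neighbour $w$, put
$$\psi=\delta_u+\tfrac12\delta_w-e_p^4-e_{p'}^4 .$$
By (4), $q(\psi)\le1+\frac94+1-\frac54-3=0$.

Let $o$ be a plain vertex outside full triangles. If a fork lies within distance $\rho+10$ of $o$, assign to $o$ the vector $\psi$ of that fork. Otherwise assign to $o$ the vector from Lemma 1. In both cases the vector is orthogonal and $q$-orthogonal to every $\chi$. Choose at least $c\,s(L)$ such vertices $o$ that are pairwise far apart. We obtain a space of dimension at least $2\tau+\nu+c\,s(L)$ on which $q\le0$. The claim follows from the min–max principle for $A^2$.

All these eigenvalues are within $\varepsilon$ of $-\alpha$. By (3), $M$ has at least as many eigenvalues of absolute value at most $C|z|^L$. By Lemma 2, some number $k\ge c\,s(L)$ of them are nonzero.

We finish with a determinant argument in the style of Lück [11]. The part of $R$ outside full triangles is a union of components and has $n=s(L)+2\sum_{\ell<L}\ell$ vertices. On this part, the product of the nonzero eigenvalues of $M$ is a nonzero element of $\mathbb Z[\alpha]$. Its conjugate is the corresponding product for $\bar M$. Since $\|M\|\le4$ and $\|\bar M\|\le8$, taking the field norm gives
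$$1\le(C|z|^L)^k\,32^n .$$
Thus $s(L)\le Cn/L$, which proves the lemma when $L_0$ is large. ∎

Call a triangle *good* if it is full at threshold $L_0$.

**Lemma 4.** *Suppose a chain of length $\ell$ has both ends on good triangles, and each end shares its triangle with another end of a chain of length at least $\ell$. Then $|z|^\ell\le C_0\varepsilon$, for an absolute constant $C_0\ge1$.*

*Proof.* Use the threshold $L=\ell$, and write $F=F(-\alpha)$. An eigenvalue of $F$ of absolute value at most $\frac14$ belongs to a branch with a zero in $[-1,1]$. That zero is within $\varepsilon$ of $-\alpha$, so the eigenvalue is $O(\varepsilon)$. For vectors $\psi,\psi'$ of bounded norm it follows that
$$|\langle\psi',F\psi\rangle|\le C\varepsilon+4\|F\psi\|\,\|F\psi'\|.\tag{5}$$

If the two triangles are distinct, let $\psi=\delta_p-\delta_{p'}$, where $p$ is an end of the given chain and $p'$ is the other end in the hypothesis. Define $\psi'$ in the same way at the second triangle. Both vectors lie in $\ker M$, so $\|F\psi\|,\|F\psi'\|\le C|z|^\ell$. Moreover $\langle\psi',F\psi\rangle$ equals $t_\ell$ or $t_\ell+t_{\ell'}$ with $\ell'\ge\ell$. By (2), its absolute value is at least $c|z|^\ell$.

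If the triangles coincide, take $\psi=\psi'=\delta_p-\delta_{p^*}$. The inner product is then $-2t_\ell+O(|z|^{2\ell})$.

In both cases (5) gives $c|z|^\ell\le C\varepsilon+C|z|^{2\ell}$, and $\ell\ge L_0$ is large. ∎

*Proof of Theorem C.* Let $L_1$ be the least integer with $|z|^{L_1}\le C_0\varepsilon$. Let $m_1$ count the chains of length less than $L_1$ with both ends on good triangles. Let $m_2\le3s(L_0)$ count all chains having an end outside good triangles.

By Lemma 4, each chain counted by $m_1$ is strictly the longest at one of its triangles. These triangles are distinct, and all their chains are shorter than $L_1$. Counting ends gives $3m_1\le2m_1+m_2$. So at most $6s(L_0)$ chains are shorter than $L_1$.

Sum Lemma 3 over $L=2^jL_0$ for $0\le j<J$, where $2^JL_0\le L_1$. Each chain contributes at most 2 to the resulting sum of the ratios $\ell/L$. Hence $J\,s(L_0)\le C\,s(L_0)$. If $\varepsilon_0$ is small we may take $J>C$. Then $s(L_0)=0$, and no chain is shorter than $L_1$. ∎

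## 4. The spectrum inside the window

Let $H$ be a cubic multigraph with real edge weights $w_e$. On functions on half-edges, define $M_w\delta_h=w_e\delta_{h^*}$, where $e=\{h,h^*\}$. Let $\Pi$ be the orthogonal projection onto the functions that sum to zero at every vertex. Define
$$W=W(H,w)=\Pi M_w\Pi,$$
acting on the range of $\Pi$. This space has dimension $2|V(H)|$, and $\|W\|\le\max|w_e|$.

**Lemma 5.** *There is an absolute constant $b>0$ with the following property. Let $B,\delta>0$, let $\ell_0$ be even and larger than a computable function of $B$ and $\delta$, and put $\gamma=bz^{\ell_0}$. Suppose that $w_e=z^{\ell(e)-\ell_0}$ satisfies $|w_e|\le B$ for all $e$. Then the eigenvalues of $Z(H,\ell)$ in $[-1,0]$ are exactly $-\alpha+\gamma(\mu_j+\epsilon_j)$, where $\mu_j$ are the eigenvalues of $W(H,w)$ and $|\epsilon_j|\le\delta$.*

*Proof.* Eliminate all chains. The vertices of $R$ are the half-edges of $H$, and $A_R=3(1-\Pi)-1$. Put $c_0=2(1-z^2)/(2+z)$ and $b=c_0/(1-g'(-\alpha))$. Then $b>0$, because $g'\le0$. For $|\mu|\le B+1$, (2) and the inequality $0.7^2<|z|$ give
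$$F(-\alpha+\gamma\mu)=3(1-\Pi)+c_0z^{\ell_0}\bigl(M_w-\mu+o(1)\bigr).$$
The error is effective and uniform in $H$ as $\ell_0\to\infty$.

So the lowest $2|V(H)|$ eigenvalues of this matrix are $c_0z^{\ell_0}(\mu_j-\mu+o(1))$, which locates their unique zeros. The other eigenvalues of $F$ are positive on $[-1,0]$, because $F(0)=3(1-\Pi)-1+o(1)$. ∎

## 5. A normal form for local rules

Fix a local rule of radius $r$, and put $r'=2r+1$ and $n=r'+1$.

A *name* is a pair consisting of a symbol and one of $4^{2r'+1}$ colours. A *label* is a rooted graph of radius at most $r'$ whose vertices are distinct names, subject to two conditions. The neighbours of the root induce two disjoint edges, and the $r$-ball about the root is allowed by the rule. There are finitely many labels.

A label $j$ is *compatible* with a label $i$ if the root of $j$ is a neighbour of the root in $i$, and the $(r'-1)$-balls about the root of $j$ in the two labels are equal.

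Consider a loopless multigraph $G$ of maximum degree at most 3 with labelled edges. The name of an edge is the root of its label, and this also gives the edge a symbol. The labelling is *proper* if adjacent edges have different labels. Let $X$ be the line graph of $G$, with one edge for each shared endpoint. An edge $e$ with label $i$ is *correct* if the following hold.

**(N)** It has four distinct neighbours in $X$. Their labels are compatible with $i$, and their names are the four neighbours of the root in $i$.

**(C)** For each induced cycle $\Gamma$ of $i$ through the root, of length $m\le r'$, exactly two closed walks of length $m$ from $e$ in $X$ visit each name of $\Gamma$ once.

**Lemma 6.**

(a) *Every model has a labelling in which all edges are correct and no label repeats within distance $n$ in $X$.*

(b) *Suppose $G$ is finite, connected and cubic, and (N) holds everywhere. Then each count in (C) is at most two. If (C) also holds everywhere, then $G$ is a model.*

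*Proof.* (a) Colour greedily so that edges within distance $2r'$ get different colours. Label each edge by its named $r'$-ball.

(b) Let $e_0,\dots,e_m$ be a walk in $X$ with $m\le r'$. By induction on $m$, its names form a walk in the label of $e_0$, and the labels of $e_0$ and $e_m$ have the same $(r'-m)$-ball about the name of $e_m$. Conversely, each walk of length at most $r'$ from the root of the label lifts uniquely to $X$. An induced cycle can be traversed in only two ways, which proves the first assertion.

Assume (C). We show by induction on $m\le r'$ that a walk whose ends have the same name is closed. For $m\le2$ this follows from (N). Let $m\ge3$.

- If some other pair of its names coincide, the subwalk between them is closed by induction. Delete it and apply induction again.
- If the names form a cycle with a chord, lift the chord from one of its ends. By induction the lift joins the two corresponding vertices of the walk, so we can again shorten the walk.
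- If the names form an induced cycle, (C) applies.

Since $r'=2r+1$, taking names is an isomorphism from each $r$-ball of $X$ to the $r$-ball of the corresponding label. In particular $X$ is simple and its neighbourhoods induce two disjoint edges. So $G$ is simple and triangle-free, and it is a model. ∎

## 6. Enforcing a local rule through $W$

Given a labelled $G$, put weights on $T(G)$ as follows. An edge with label $i$ gets weight $\frac32a_i$ and is called *strong*. The triangle edges get weight $\eta$ and are called *weak*. Write $W_G$ for the resulting operator $W$.

**Proposition 7.** *Given a local rule and $B\ge1$, one can compute values $a_i=\frac23z^{k_i}$ and $\eta=z^k$, with $k_i$ and $k$ positive and even, and sets $S_1\subset\operatorname{int}S_2$ with $S_2\subseteq[-1,1]$, such that the following hold. The sets are finite unions of closed intervals with algebraic endpoints.*

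(i) *Every model has a labelling with $\sigma(W_G)\subseteq S_1$.*

(ii) *Let $H$ be a finite connected cubic multigraph with weights in $z^{\mathbb Z}$ of absolute value at most $B$. If $\sigma(W(H,w))\subseteq S_2$, then $(H,w)$ is the weighted truncation of a labelled model.*

### 6.1. A polynomial identity

For now treat the $a_i$ and $\eta$ as indeterminates, and let $\mathbb F$ be the field of rational functions in the $a_i$ over $\mathbb Q$.

Write $W_G=W_0+\eta V$. Each strong edge $e$ with label $i$ contributes a four-dimensional block to $W_0$, with eigenvalues $a_i,-a_i,0,0$. The unit eigenvector for $a_i$ is $\varphi_e=\frac{\sqrt3}2\Pi(\delta_h+\delta_{h^*})$, where $e=\{h,h^*\}$. It equals $-1/\sqrt{12}$ on each of the four adjacent weak half-edges. So the entry of $(x-W_0)^{-1}$ between any two of these half-edges has the form
$$\frac1{12(x-a_i)}+\frac{b'}{x+a_i}+\frac{b''}{x},\qquad b',b''\in\mathbb Q.\tag{6}$$

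A *patch* is a connected, simple, triangle-free, labelled graph $\mathcal B$ of maximum degree at most 3 with a root edge. We require that the root is correct, that its label $i$ occurs only once, and that all edges are within distance $n$ of it in the line graph. There are finitely many patches.

Define $W_{\mathcal B}$ as above, with one block for each edge and one weak edge for each adjacent pair of edges. The simple eigenvalue $a_i$ of $W_0$ continues to an eigenvalue $\lambda_{\mathcal B}=a_i+O(\eta^2)$ in $\mathbb F[[\eta]]$.

Below, $\operatorname{ord}$ is the $\eta$-adic valuation on Puiseux series over the algebraic closure of $\mathbb F$.

**Lemma 8.** *Given a finite nonempty set of pairs $(\lambda,m)\in\mathbb F[\eta]\times\mathbb Z_{\ge0}$, one can compute a nonconstant monic $P\in\mathbb F[\eta][x]$ and an integer $E\geq0$ with this property: $\operatorname{ord}P(y)\ge E$ if and only if $\operatorname{ord}(y-\lambda)\ge m$ for one of the pairs.*

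*Proof.* Use induction on the largest $m$. If some $m$ is $0$, take $P=x$ and $E=0$.

Otherwise group the pairs by the constant term $c$ of $\lambda$. Apply induction to the pairs $((\lambda-c)/\eta,m-1)$ in each group, obtaining $P_c$ of degree $d_c$ and an integer $E_c$. Let $E$ be a common multiple of the numbers $d_c+E_c$, and put
$$P(x)=\prod_c\Bigl(\eta^{d_c}P_c\bigl((x-c)/\eta\bigr)\Bigr)^{E/(d_c+E_c)}.$$
If $\operatorname{ord}y<0$, then $\operatorname{ord}P(y)<0$. Otherwise every factor has order zero at $y$, except possibly the one for which $c$ is the constant term of $y$. The claim follows. ∎

Apply Lemma 8 to the pairs $(\lambda_{\mathcal B}\bmod\eta^n,\,n)$ for all patches, together with $(0,1)$ and all $(-a_i,1)$. Fix the resulting $P$ and $E$. For each of these pairs, $P(\lambda+\eta^mt)$ is divisible by $\eta^E$ as a polynomial in $t$.

**Lemma 9.** *Let $G$ be a finite, connected, loopless, properly labelled cubic multigraph. If $P(W_G)\equiv0\pmod{\eta^E}$, then $G$ is a model.*

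*Proof.* Fix a label $i$ occurring $N$ times. Every eigenvalue $y$ of $W_G$ has $\operatorname{ord}P(y)\ge E$. So the $N$ eigenvalues with constant term $a_i$ agree modulo $\eta^n$ with $\lambda_{\mathcal B_1},\dots,\lambda_{\mathcal B_N}$, for some patches with root label $i$.

*Condition (N).* Let $\Phi$ be the matrix indexed by the edges with label $i$ whose $(e,e')$ entry is $\frac1{12}$ times a sum over the two-step walks from $e$ to $e'$ in $X$. Each summand is the entry (6) for the middle edge, evaluated at $x=a_i$. Taking a Schur complement at $x=a_i+\eta^2y$ shows that the $\eta^2$-coefficients of our $N$ eigenvalues are the eigenvalues of $\Phi$.

Let $J$ be a set of labels not containing $i$. Let $A_J$ be the adjacency matrix of $X$ between label $i$ and the labels in $J$. Substitute $a_i=1$, $a_j=1-s$ for $j\in J$, and $a_j=2$ otherwise, and let $s\to0$. By (6), $144s\,\Phi\to A_JA_J^{\mathsf T}$. The same calculation applies in each patch. So the eigenvalues of $A_JA_J^{\mathsf T}$ are the numbers of neighbours with label in $J$ of the roots of $\mathcal B_1,\dots,\mathcal B_N$.

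If $J$ consists of the other labels incompatible with $i$, this gives $A_J=0$. If $J$ consists of the compatible labels whose root is a given neighbour of the root of $i$, it gives $A_JA_J^{\mathsf T}=I$. This proves (N) for every label.

*Condition (C).* Expanding $\log\det(x-W_G)$, as in [9, Ch. II], shows that the sum of the $N$ eigenvalues is
$$Na_i+\sum_{m\ge1}\frac{\eta^m}m\operatorname*{Res}_{x=a_i}\operatorname{tr}\bigl((x-W_0)^{-1}V\bigr)^m .$$
The trace is a sum, over closed walks of length $m$ in $X$, of products of entries (6).

Let $3\le m\le r'$, and let $j_1,\dots,j_{m-1}$ be distinct labels other than $i$. Differentiate the $\eta^m$-coefficient once in each of $a_{j_1},\dots,a_{j_{m-1}}$. Walks missing some $j_t$ are killed, and walks missing $i$ have zero residue. So only walks visiting each of these $m$ labels exactly once remain.

Now set $a_i=1$ and all $a_{j_t}=1-s$, multiply by $12^ms^{2m-2}$, and let $s\to0$. By (6), the result is the number of such walks starting at label $i$. The same formula holds in each patch, and $m<n$. So this number equals the sum of the corresponding numbers for $\mathcal B_1,\dots,\mathcal B_N$.

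Given an induced cycle $\Gamma$ as in (C), sum over all sets of labels containing $i$ whose roots are the names of $\Gamma$, each taken once. The counts in (C) at the $N$ edges with label $i$ then add up to $2N$. Each is at most two by Lemma 6(b), so each equals two. By the same lemma, $G$ is a model. ∎

### 6.2. Choice of parameters and proof of (i)

An entry of $P(W_G)\Pi$ depends only on a labelled ball of bounded radius. So, for all properly labelled $G$, these entries lie in one computable finite set $\mathcal E\subset\mathbb F[\eta]$.

Choose distinct values $a_i=\frac23z^{k_i}$, with $k_i$ positive and even, at which the coefficients of $P$ and of the members of $\mathcal E$ are defined and the nonzero ones stay nonzero. Such values can be found by search, because a nonzero polynomial cannot vanish on a product of infinite sets.

From now on constants may depend on the $a_i$. For all small $\eta>0$ we have:

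**(P1)** A member of $\mathcal E$ whose value is at most $2\eta^{E-1/2}$ in absolute value is divisible by $\eta^E$ in $\mathbb F[\eta]$.

**(P2)** If all entries of $P(W_G)\Pi$ are divisible by $\eta^E$, then $\|P(W_G)\|\le\eta^{E-1/2}$.

For $t=1,2$, let $S_t$ consist of the real $x$ with $|P(x)|\le t\eta^{E-1/2}$ that lie either within $t\eta^{3/2}$ of one of $-\eta,\ \eta/2,\ a_i$, or within $t\eta$ of some $-a_i$.

To prove (i), label a model as in Lemma 6(a). The edges within distance $n$ of an edge $e$ form a patch $\mathcal B$. Its eigenvector $\psi_e=\varphi_e+O(\eta)$ has size $O(\eta^d)$ at distance $d$ from $e$. Hence $(W_G-\lambda_{\mathcal B})\psi_e=O(\eta^n)$.

Keep $G$ fixed and let $\eta\to0$. A unit eigenvector of $W_G$ with eigenvalue near $a_i$ has inner product bounded away from zero with some $\psi_e$. So its eigenvalue is $\lambda_{\mathcal B}+O(\eta^n)$ for some patch $\mathcal B$. All other eigenvalues are $O(\eta)$ or $-a_i+O(\eta)$. Thus $P(W_G)=O(\eta^E)$, and (P2) applies.

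It remains to locate the eigenvalues to first order. The compression of $V$ to the $a_i$-eigenspace of $W_0$ is zero. Its compression to $\ker W_0$ is $-\frac12$ times the adjacency matrix of the weak triangles, which has eigenvalues $-1$ and $\frac12$. The errors are $O(\eta^2)$ uniformly in $G$, and $\|V\|\le1$. So $\sigma(W_G)\subseteq S_1$ for all small $\eta$, independently of $G$.

### 6.3. Forcing the weights

**Lemma 10.** *Given $0<\theta<\min z^{k_i}$, one can compute $\delta_0>0$ with the following property. Suppose $H$ has weights in $z^{\mathbb Z}$ bounded by $B$, and $\sigma(W)$ lies within $\delta_0$ of $\{0\}\cup\{\pm a_i\}$. Then the edges with $|w_e|>\theta$ form a matching without loops, and their weights are among the $z^{k_i}$.*

*Proof.* Put $P_0(x)=x\prod_i(x^2-a_i^2)$. First suppose that $P_0(W)=0$ exactly, allowing $H$ to be infinite and weights to be zero.

Conjugate this identity. The matrix $\bar W$ is symmetric and locally finite, with nonnegative weights, and $\bar P_0(\bar W)=0$. Every finitely supported vector generates a finite-dimensional invariant subspace. So $\bar W$ is bounded, with spectrum in $\{0\}\cup\{\pm\bar a_i\}$.

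A loop of weight $\bar w\neq0$ would give the eigenvalue $-\bar w\notin\pm\frac23\bar z^{\mathbb Z}$, so there is no such loop. For any other edge $e=\{h,h^*\}$, let $u,u^*$ be the unit vectors along $\Pi\delta_h$ and $\Pi\delta_{h^*}$. Then
$$\langle u^*,\bar Wu\rangle=\tfrac23\bar w_e+\tfrac16\sum_{f\text{ parallel to }e}\bar w_f .$$
Thus the conjugate weights are bounded. Unless all vanish, they have a positive maximum $\bar w_e$, and $\frac23\bar w_e\le\|\bar W\|\le\bar w_e$.

The norm is one of the $\bar a_i\in\frac23\bar z^{\mathbb Z}$, so it equals $\frac23\bar w_e$. Hence $w_e=z^{k_i}$, parallel edges have weight zero, and $\bar Wu=\frac23\bar w_eu^*$. This equation and its counterpart for $u^*$ force all edges meeting $e$ to have weight zero. So the edges of maximum conjugate weight split off as direct summands. Set their weights to zero and repeat. This proves the conclusion in the exact case.

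Now consider connected cubic multigraphs with a root edge and with weights in $\{0\}\cup z^{\mathbb Z}$ bounded by $B$. They form a compact space in the local topology. Those in which the conclusion fails at the root form a closed and open subset. By the exact case, the continuous function
$$\sum_h4^{-\operatorname{dist}(\mathrm{root},h)}\,\|P_0(W)\Pi\delta_h\|$$
is positive on this subset. Its minimum there can be approximated to any accuracy by listing balls of large radius and rounding small weights to zero. So a positive lower bound can be computed. Under the hypothesis of the lemma the function is $O(\delta_0)$, which determines $\delta_0$. ∎

*Proof of Proposition 7(ii).* Choose $\theta$ small, and then $\eta=z^k$ so small that Lemma 10 applies whenever $\sigma(W)\subseteq S_2$. Call the edges of the matching strong and all other edges weak. Write $W=W_0+W_1$ accordingly.

Let $\omega\le\theta$ be the largest absolute value of a weak weight. Let $\Pi_0$ be the projection onto $\ker W_0$, which consists of the zero-sum functions vanishing on strong half-edges.

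*Step 1: $\omega\le24\eta$.* We claim that $\|\Pi_0W_1\Pi_0\|\ge\omega/6$. Let $e=\{h,h^*\}$ attain $\omega$. If $e$ is a loop, test on $\delta_h-\delta_{h^*}$. Otherwise choose further weak half-edges $h_1,h_2$ at its two ends. The matrix element between $\delta_h-\delta_{h_1}$ and $\delta_{h^*}-\delta_{h_2}$ is $w_e$ or $w_e+w_f$ for a weak edge $f$. Its absolute value is at least $(1-|z|)\omega$, which proves the claim.

The eigenvalues of $W$ near zero differ from those of $\Pi_0W_1\Pi_0$ by $O(\omega^2)$. So $\omega/6\le2\eta+O(\omega^2)$, and $\omega\le24\eta$ if $\theta$ is small. It follows that $U=\eta^{-1}\Pi_0W_1\Pi_0$, acting on $\ker W_0$, satisfies
$$\|U^2+\tfrac12U-\tfrac12\|=O(\eta^{1/2}).\tag{7}$$

*Step 2: the weak weights.* Let $h,h'$ be weak half-edges at one vertex that do not together form a loop, with weights $\eta w$ and $\eta w'$. For $\psi=\delta_h-\delta_{h'}$ we have $\langle\psi,U\psi\rangle=0$. So (7) gives $\|U\psi\|^2=1+O(\eta^{1/2})$.

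If the two far ends are different vertices, then
$$\|U\psi\|^2=\pi w^2+\pi'w'^2 ,$$
where each coefficient is $\frac12$ if that far end meets a strong edge and $\frac23$ otherwise. If the far ends coincide, then $\|U\psi\|^2$ is $\frac12(w+w')^2$ or $\frac23(w^2+ww'+w'^2)$.

We determine when one of these forms equals 1 with $w,w'\in\{0\}\cup z^{\mathbb Z}$. The form $\frac12(w+w')^2$ never does, since $\sqrt2\notin\mathbb Q(\sqrt{13})$. For the other forms, the equation and its conjugate give $w^2,\bar w^2\le2$. This forces $w\in\{0,1\}$, and likewise $w'\in\{0,1\}$. So the only solution is $\pi=\pi'=\frac12$ and $w=w'=1$.

The possible pairs $(w,w')$ lie in a fixed compact set in which $(1,1)$ is isolated. Hence for small $\eta$ this solution must hold exactly.

It follows that every vertex meets a strong edge. Indeed, a vertex $v$ that did not would have such a pair $h,h'$, and so a weak neighbour that does meet one. The two weak half-edges at that neighbour then show that $v$ meets a strong edge.

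*Step 3: the weak cycles.* The weak edges now form loops and cycles of length at least 3, the latter with all weights $\eta$. A weak loop of weight $\eta w$ gives $U$ the eigenvalue $-w$. Since $-\frac12\notin z^{\mathbb Z}$, (7) forces $w=1$. On a weak cycle of length $m\ge3$, the eigenvalues of $U$ are $-\cos(2\pi j/m)$, so (7) forces $m=3$.

The compression of $W_1$ to the $a_i$-eigenspace of $W_0$ is $\eta/12$ times a nonnegative integer matrix. That matrix counts the weak edges joining strong edges of weight $z^{k_i}$, including those joining such an edge to itself. The eigenvalues of $W$ near $a_i$ are within $2\eta^{3/2}$ of $a_i$, so the matrix is zero.

Thus there are no weak loops, and $H=T(G)$ for a loopless, properly labelled $G$. Finally $\|P(W_G)\|\le2\eta^{E-1/2}$. By (P1) and Lemma 9, $G$ is a model.

Every smallness condition on $\theta$ and $\eta$ comes from an absolute constant, an explicit estimate, a finite list, or Lemma 10. So all the choices are effective. ∎

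## 7. Proof of Theorem B

We pass from multigraphs to simple graphs by truncation, as in [10]. For a loopless cubic multigraph $Z$, the graph $T(Z)$ is the line graph of the subdivision of $Z$, so it is simple.

Put $f(x)=x^2-x-3$, which maps $[1,3]$ bijectively onto $[-3,3]$. The nonzero eigenvalues of $A_{T(Z)}+2$ are those of $\begin{pmatrix}3I&N\\N^{\mathsf T}&2I\end{pmatrix}$, where $N$ is the incidence matrix of $Z$ and $NN^{\mathsf T}=3+A_Z$. Hence
$$\sigma(T(Z))\subseteq[-2,0]\cup[1,3],\qquad f\bigl(\sigma(T(Z))\cap[1,3]\bigr)=\sigma(Z).\tag{8}$$

Conversely, a connected regular graph on more than 36 vertices with least eigenvalue at least $-2$ is a line graph or a cocktail party graph [2]. If it is cubic, it is therefore the line graph of a $(2,3)$-biregular bipartite graph. So it equals $T(Z)$ for a loopless cubic multigraph $Z$.

**The encodings.** Fix an integer $B\ge\max(1,C_0b)$ and apply Proposition 7. Choose $\delta>0$ with $S_1+[-3\delta,3\delta]\subseteq S_2$. Choose an even $\ell_0\ge4$ large enough for Lemma 5 and so that $\gamma=bz^{\ell_0}\le\min(\varepsilon_0,\frac14)$.

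An *encoding* of a model $G$ is a graph $T(Z(T(G),\ell))$ arising from a labelling of $G$. Here $\ell=\ell_0+k_i$ on edges with label $i$, and $\ell=\ell_0+k$ on triangle edges. These operations preserve planarity, and $G$ is a minor of each encoding. So an encoding is planar exactly when $G$ is.

**Gaps at $\pm1$.** We claim that there is a computable $\kappa\in(0,1)$ such that no $Z=Z(T(G),\ell)$ has an eigenvalue in $[-1-\kappa,-1]\cup(0,1+\kappa]$.

By (1), $F(-1)\succeq\min\frac{\ell-2}{\ell+2}\,I\succeq\frac13I$. Only finitely many chain lengths occur, so continuity gives the gap at $-1$.

For the other gap, write $A_Z=A'+A''$. Here $A'$ is the adjacency matrix of the disjoint triangles and digons, which we call blocks, and $A''$ is that of the remaining perfect matching. Decompose $\psi=\psi_++\psi_-$, where $\psi_+$ is constant on blocks and $\psi_-$ sums to zero on each block. Then
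$$\langle\psi_+-\psi_-,(A_Z-\lambda)\psi\rangle\ \ge\ \langle\psi_+,(1+A'')\psi_+\rangle+(1-\lambda)\|\psi_+\|^2+\lambda\|\psi_-\|^2 .$$
The first term on the right is the sum of $(\psi_+(u)+\psi_+(v))^2$ over the matching edges $uv$.

Each triangle of $T(G)$ gives a cycle of $3(\ell_0+k+1)$ blocks, an odd number. So the blocks can be partitioned into connected non-bipartite pieces of bounded size. The first term is therefore at least $\kappa'\|\psi_+\|^2$ for a computable $\kappa'>0$. This proves the claim.

**The set $K$.** For $t=1,2$ put
$$K_t=[-3,-1-\kappa/t]\ \cup\ \bigl(-\alpha+\gamma(S_1+[-t\delta,t\delta])\bigr)\ \cup\ [1+\kappa/t,3].$$
Compute a rational set $K'\subseteq[1,3]$ with $K_1\subseteq f(K')\subseteq K_2$, and let $K=[-2,0]\cup K'$.

By Proposition 7(i), Lemma 5 and the claim, every model has a labelling with $\sigma(Z)\subseteq K_1$. By (8), the corresponding encoding has spectrum in $K$.

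Conversely, let $Y$ be a sufficiently large cubic graph with $\sigma(Y)\subseteq K$. Then $Y=T(Z)$ with $\sigma(Z)\subseteq K_2$. If $Z$ has no plain vertex, it is a ring of $m$ digons, with eigenvalues $\pm|2+e^{2\pi ij/m}|$. For large $m$ one of these lies in $[1,1+\kappa/2)$, which is impossible.

So Theorem C applies with $\varepsilon=\gamma$. It gives $Z=Z(H,\ell)$ with $|z|^{\ell(e)-\ell_0}\le C_0b\le B$. By Lemma 5, $\sigma(W(H,w))\subseteq S_2$. By Proposition 7(ii), $Y$ is an encoding of a model. ∎

## 8. Proof of Theorem A and the Corollary

The condition $\sigma(Y)\subseteq K$ is decidable for rational $K$, so both problems lie in $\Pi^0_2$.

For hardness, consider a Turing machine started on a blank one-way infinite tape, with a distinguished state. We let it idle if it halts. Deciding whether it visits the distinguished state infinitely often is $\Pi^0_2$-complete, since the machine can visit that state once for each element of a given recursively enumerable set [13].

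A *picture* is a finite connected set of cells with partially defined east, west, north and south neighbours, opposite directions being inverse to each other. Whenever a cell has a horizontal and a vertical neighbour, we require the square they span to be completed. A missing neighbour marks a side of the picture. Following neighbours unfolds a picture to a rectangle, an infinite strip, or a doubly periodic plane.

Give the cells three layers of data.

1. *Tiles.* Each cell carries a tile from a fixed Wang tile set that tiles the plane but not periodically [1], and adjacent tiles match. This excludes the plane.
2. *Diagonals.* Each cell carries a bit that is constant along north-east diagonals. The bit is 0 on the bottom and right sides. It is 1 on left cells not in the bottom row, and on top cells not in the right column. This excludes strips and forces rectangles to be squares.
3. *Computation.* The bottom row is the initial configuration of the machine, with the head at the left end. Each later row is the next configuration. In the top row the head is in the distinguished state.

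By time $t$ the head has moved at most $t$ cells. So valid pictures are squares, and one of side $t+1$ exists exactly when the machine is in the distinguished state at time $t$. There are finitely many valid pictures of each size.

Turn a picture into a triangle-free cubic graph as follows. Replace each cell by a 4-cycle with one vertex for each direction, and join the facing vertices of neighbouring cells. For each missing neighbour, attach a cube with one subdivided edge, by an edge to the subdividing vertex. Use edge symbols to record the role of each edge and the data of each cell.

All the requirements concern balls of bounded radius, so they form a local rule computable from the machine. Its models are planar. There are infinitely many of them exactly when the distinguished state is visited infinitely often.

Let $K$ be the set given by Theorem B. If the state is visited infinitely often, then $K$ is planar spectral. Otherwise $K$ is not even spectral. This proves Theorem A. ∎

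*Proof of the Corollary.* (1) Given such a bound, $K$ would be spectral exactly when some cubic graph exceeding the bound has spectrum in $K$. This would put a $\Pi^0_2$-complete problem in $\Sigma^0_1$.

(2) The spectrum of a possibly infinite 3-regular graph avoids $(a,a')$ exactly when all finite principal minors of $(A-a)(A-a')$ are nonnegative. By König's lemma, the existence of an infinite connected example with spectrum in $K$ is thus a $\Pi^0_1$ condition. It holds for every spectral $K$, by taking a local limit. If the converse held, a $\Pi^0_2$-complete problem would lie in $\Pi^0_1$.

(3) Otherwise a search through proofs would decide whether $K$ is spectral. ∎

Our sets $K$ have an unbounded number of components. We do not know whether the problem is decidable for a single gap interval.
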